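\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,times}

\title{Non-euclidean maximal norms on Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ku}{\mathcal}
\newcommand{\eps}{\epsilon}
\newcommand{\inv}{^{-1}}
\newcommand{\GL}{{\rm GL}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}

\begin{document}

\begin{abstract}
We show that every infinite-dimensional real or complex Hilbert space has an equivalent maximal norm that is not euclidean, answering a question of V. Ferenczi and C. Rosendal. In fact, every bounded representation on Hilbert space takes its values in a maximal bounded group once enough copies of the regular representation are added to it.

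We also show that every space isomorphic to a Hilbert space is almost isometric to a $1$-complemented subspace of a maximal renorming of Hilbert space.
\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with the maximal bounded groups of operators on Hilbert space. Scalars may be real or complex throughout. For a Banach space $X$ and a subgroup $G\leq\GL(X)$, we write $\norm G=\sup_{g\in G}\norm g$ and call $G$ {\em bounded} if this number is finite. Equivalently, $G$ preserves some equivalent norm, for instance $x\mapsto\sup_{g\in G}\norm{gx}$. A norm is {\em maximal}, in the sense of A. Pe\l czy\'nski and S. Rolewicz \cite{rolewicz}, if its group of linear isometries is maximal among the bounded subgroups of $\GL(X)$. Thus every equivalent norm preserved by a maximal bounded group is maximal.

In finite dimensions, the maximal norms are precisely the {\em euclidean} ones, that is, those induced by inner products. In infinite dimensions, V. Ferenczi and C. Rosendal \cite{duke} found spaces without any equivalent maximal norm, while S. J. Dilworth and B. Randrianantoanina \cite{DR} showed that $\ell_p$, for $1<p<\infty$ and $p\neq2$, carries bounded groups lying in no maximal one. For Hilbert space itself, the following was asked in \cite[Problem 1]{FR} and again in \cite[Problem 2.20(a)]{survey}.

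\begin{prob}\label{prob}
Must an equivalent maximal norm on a Hilbert space be euclidean?
\end{prob}

A bounded group is {\em unitarisable} if it preserves an equivalent euclidean norm, so a counterexample amounts to a maximal bounded group that is not unitarisable. Non-unitarisable bounded groups have been known since the work of L. Ehrenpreis and F. I. Mautner \cite{EM}. However, an increasing union of bounded groups need not be bounded, so Zorn's lemma does not apply directly. In \cite{FR}, the problem is approached through a triangular representation $\lambda_d$ of ${\rm Aut}(T)$ on $\ell_2(T)\oplus\ell_2(T)$, where $T$ is the $\aleph_0$-regular tree. The main theorem there describes the bounded groups that contain the image of $\lambda_d$ and preserve the first summand, but it leaves open whether any of them is maximal. Rigidity results for renormings of Hilbert space, under additional hypotheses, are due to J. Talponen \cite{talponen} and M. Miglioli \cite{miglioli}.

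We answer Problem \ref{prob} in the negative.

\begin{thm}\label{main}
Every infinite-dimensional Hilbert space $\ku H$ has equivalent maximal norms at arbitrarily large Banach--Mazur distance from the euclidean norm. Moreover, $\GL(\ku H)$ contains infinitely many pairwise non-conjugate, non-unitarisable, maximal bounded subgroups.
\end{thm}

Such groups turn out to be abundant. For a bounded representation $\pi$, let $\norm\pi$ denote the bound of its image.

\begin{thm}\label{reps intro}
Let $\pi$ be a bounded representation of a countable group $\Gamma$ on a separable Hilbert space, and let $\sigma$ be the sum of countably many copies of the left regular representation of $\Gamma$. Then the image of $\pi\oplus\sigma$ is contained in an irreducible maximal bounded group $M$ with $\norm M\leq3\max(\norm\pi,6)$.
\end{thm}

If $\pi$ is not unitarisable, then neither is $M$. This applies to the restriction of $\lambda_d$ to the free group $\mathbb F_\infty$, and we shall prove a version for all cardinalities that covers ${\rm Aut}(T)$ itself. By the recent solution of Dixmier's problem \cite{openai, alekseev}, which our proofs do not use, every non-amenable countable group has such a representation $\pi$.

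We can also prescribe the geometry of the maximal norm. Call a Banach space {\em hilbertian} if it is isomorphic to a Hilbert space. W. Lusky \cite{lusky} showed that every separable Banach space is $1$-complemented in a separable {\em almost transitive} space, meaning one whose isometry group has dense orbits in the unit sphere. The next result is a counterpart of his within the hilbertian spaces.

\begin{thm}\label{embedding intro}
Let $X$ be a separable hilbertian space and let $\eps>0$. Then there are a separable hilbertian space $Y$ with a maximal norm and a $1$-complemented subspace $X'\subseteq Y$ at Banach--Mazur distance less than $1+\eps$ from $X$, such that the unit sphere of $X'$ lies in the closure of a single orbit of the isometry group of $Y$. One can take $X'$ isometric to $X$ if and only if $X$ is $2$-uniformly convex and $2$-uniformly smooth.
\end{thm}

All these results rest on a weakening of almost transitivity. For $0<r\leq1$, say that a group $G$ of isometries of $Y$ is {\em weakly $r$-transitive} if, for all unit vectors $x,y\in Y$, the vector $ry$ belongs to the weak closure of $Gx$. Every bounded group containing such a $G$ has bound at most $1/r$, and so Zorn's lemma becomes available. For every $r<1/2$, we shall construct weakly $r$-transitive groups on hilbertian spaces that are far from euclidean. We do not reach $r=1$, which would give a non-euclidean almost transitive norm on Hilbert space. The isometric part of Mazur's rotation problem \cite{survey} is therefore left open.

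The construction alternates between two steps. The first produces an invariant norm for which every unit vector is a contact point of both an inner and an outer ellipsoid. It is an envelope argument in the spirit of J.-M. Lasry and P.-L. Lions \cite{LL}, with their fixed quadratic kernel replaced by a convex set of forms. The second adds new isometries by gluing copies of the space along a tree. It descends from Lusky's construction and from the bounded representations of free groups and free products of T. Pytlik and R. Szwarc \cite{PS}, M. Bo\.zejko \cite{bozejko} and J. Wysocza\'nski \cite{wysoczanski}. The main point is that neither step increases the constant of isomorphism with Hilbert space, so that both can be repeated infinitely often.


\section{Invariant norms with contact ellipsoids at every point}\label{contact}
By a {\em form} on a Banach space $X$ we mean a function $q(z)=\langle z|z\rangle_q$, where $\langle\cdot|\cdot\rangle_q$ is a bounded hermitian form, linear in the first variable. Forms are ordered pointwise and given the topology of pointwise convergence. By Tychonoff's theorem, a closed set of forms that is uniformly bounded on the unit ball is compact. For $C\geq1$, consider the compact convex set of forms
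$$
\ku E_C(X)=\{q\;:\;q\leq\norm\cdot^2\leq Cq\}.
$$
We say that $X$, or its norm, is {\em $C$-tight} if, for every $x\in X$, there are $p,q\in\ku E_C(X)$ with
$$
p(x)=\norm x^2=Cq(x).
$$
A $C$-tight space is hilbertian. It is also $C'$-tight for all $C'\geq C$, as one sees by replacing $q$ with $Cq/C'$. We say {\em tight} when the constant is immaterial.

We shall use the following case of the minimax theorem \cite{fan}. If $K$ is a non-empty compact convex set, $L$ is a non-empty convex set, and $\Phi\colon K\times L\to\mathbb R$ is affine in each variable and continuous in the first, then $\sup_K\inf_L\Phi=\inf_L\sup_K\Phi$.

\begin{thm}\label{completion}
Let $\ku Q$ be a non-empty set of forms on a hilbertian space $\ku H$, each equivalent to the square of the norm, and suppose that $q\leq Cq'$ for all $q,q'\in\ku Q$. Then there is an equivalent $C$-tight norm $\norm\cdot$ on $\ku H$ with $\ku Q\subseteq\ku E_C(\ku H,\norm\cdot)$ that is preserved by every $g\in\GL(\ku H)$ satisfying $\ku Q\circ g=\ku Q$.
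\end{thm}

\begin{proof}
Passing to the closed convex hull, we may assume that $\ku Q$ is compact and convex. Let $\ku P$ consist of the forms $p=q+|\ell|^2$, with $q\in\ku Q$ and $\ell\in\ku H^*$, that satisfy $p\leq Cq'$ for all $q'\in\ku Q$. Define
$$
\norm z^2=\sup_{p\in\ku P}p(z).
$$
As $\ku Q\subseteq\ku P$, we have $q\leq\norm\cdot^2\leq Cq$ for all $q\in\ku Q$. So this is an equivalent norm, and it plainly has the required invariance. Write $\ku E=\ku E_C(\ku H,\norm\cdot)$. Every element of $\ku P$ dominates an element of $\ku Q$, whence $\ku P\subseteq\ku E$. By compactness, for each $x$ there is thus $p\in\ku E$ with $p(x)=\norm x^2$. Again by compactness, it only remains to find, for fixed $x\in\ku H$ and $\eps>0$, some $\tilde q\in\ku E$ with $C\tilde q(x)\leq\norm x^2+2\eps$.

Let $\ku M$ be the convex set of finitely supported probability measures $\mu$ on $\ku Q\times\ku H$ with $\int\xi\,d\mu=0$, where $(q',\xi)$ denotes the variable of integration. For $q\in\ku Q$, set
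$$
\phi_q(y)=\inf_{\mu\in\ku M}\int(Cq'-q)(y+\xi)\,d\mu.
$$
This is the convex envelope of the non-negative function $\inf_{q'\in\ku Q}(Cq'-q)$, and $\phi_q(ty)=|t|^2\phi_q(y)$ for all scalars $t$. Hence $\sqrt{\phi_q}$ is a continuous seminorm. By the Hahn--Banach theorem, there is $\ell\in\ku H^*$ with $|\ell|^2\leq\phi_q$ and $|\ell(x)|^2=\phi_q(x)$. Then $q+|\ell|^2\in\ku P$, and so $q(x)+\phi_q(x)\leq\norm x^2$. In other words, the function
$$
\Phi(q,\mu)=q(x)+\int(Cq'-q)(x+\xi)\,d\mu=\int Cq'(x+\xi)\,d\mu-\int q(\xi)\,d\mu
$$
satisfies $\inf_\mu\Phi(q,\mu)\leq\norm x^2$ for every $q\in\ku Q$. The minimax theorem now gives a single $\mu\in\ku M$ such that
\begin{equation}\label{minimax}
\int Cq'(x+\xi)\,d\mu-m\leq\norm x^2+\eps,
\qquad\text{where }\;m=\min_{q\in\ku Q}\int q(\xi)\,d\mu.
\end{equation}

Let $p\in\ku P$, let $y\in\ku H$ and let $t$ be a scalar. Since $p$ dominates an element of $\ku Q$ and $\xi$ has mean zero,
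$$
p(y)+|t|^2m\leq\int p(y+t\xi)\,d\mu\leq\int Cq'(y+t\xi)\,d\mu.
$$
Taking the supremum over $p$ and expanding, we obtain
\begin{equation}\label{paraboloid}
\norm y^2\leq C\bar q(y)+2\,{\rm Re}\big(\bar t\,k(y)\big)+|t|^2\tau,
\end{equation}
where
$$
\bar q=\int q'\,d\mu\in\ku Q,\qquad k(y)=C\int\langle y|\xi\rangle_{q'}\,d\mu,\qquad\tau=\int Cq'(\xi)\,d\mu-m+\eps>0.
$$
The minimum over $t$ of the right hand side of (\ref{paraboloid}) is $C\tilde q(y)$, where $\tilde q=\bar q-|k|^2/(C\tau)$. Thus $\tilde q\leq\bar q\leq\norm\cdot^2\leq C\tilde q$, which means that $\tilde q\in\ku E$. Finally, taking $y=x$ and $t=1$ and using (\ref{minimax}), we find that $C\tilde q(x)\leq\norm x^2+2\eps$.
\end{proof}

\begin{cor}\label{invariant tight}
Let $G$ be a bounded group on a Hilbert space $(\ku H,|\cdot|)$ and let $C\geq\norm G^2$. Then $G$ preserves a $C$-tight norm $\norm\cdot$ with $|\cdot|^2\leq\norm\cdot^2\leq C|\cdot|^2$.
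\end{cor}

\begin{proof}
Apply Theorem \ref{completion} to the forms $z\mapsto|gz|^2$, for $g\in G$.
\end{proof}

For the gluing, the inner and outer ellipsoids at a point must be replaced by a single form. Let $\beta\geq1$. A {\em $(\beta,C)$-centre} at a unit vector $x\in X$ is a pair $(x^*,c)$, consisting of a functional with $x^*(x)=\norm{x^*}=1$ and a form $c\geq0$ with $c(x)=0$, such that
\begin{equation}\label{centre}
\beta\inv|x^*|^2+c\;\leq\;\norm\cdot^2\;\leq\;\beta|x^*|^2+Cc.
\end{equation}

\begin{lemma}\label{centres}
Every unit vector of a $C$-tight space has a $(2,C)$-centre and a $(1,C^2)$-centre.
\end{lemma}

\begin{proof}
Given a unit vector $x$, choose $p,q\in\ku E_C(X)$ with $p(x)=1=Cq(x)$. The non-negative form $Cq-p$ vanishes at $x$, so $\langle\cdot|x\rangle_p=C\langle\cdot|x\rangle_q$. Call this functional $x^*$. Then $x^*(x)=1$ and $|x^*|^2\leq p\leq\norm\cdot^2$. Writing $z=tx+w$ with $t=x^*(z)$, we have
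$$
|t|^2+p(w)=p(z)\leq\norm z^2\leq Cq(z)=|t|^2+Cq(w).
$$
As $q\leq Cp$, the form $z\mapsto p(w)$ gives a $(1,C^2)$-centre.

Now put $c(z)=\frac12\big(p(w)+q(w)\big)$. On the one hand, $\norm z^2\geq\frac12\big(p(z)+q(z)\big)\geq\frac12|t|^2+c(z)$. On the other hand, by convexity,
$$
\norm z^2\leq\tfrac12\norm{2tx+w}^2+\tfrac12\norm w^2\leq\tfrac12\big(4|t|^2+Cq(w)\big)+\tfrac12Cp(w)=2|t|^2+Cc(z).
$$
So $(x^*,c)$ is a $(2,C)$-centre.
\end{proof}


\section{Gluing copies of a space along a tree}\label{gluing}
We shall glue two copies of a space by making two of their unit vectors correlated, with coefficient $r$. The permitted coefficients are governed by a scalar inequality. Say that $r\in(0,1)$ is {\em $(\beta,C)$-admissible} if there is $\alpha>0$ such that, for all scalars $a$ and $b$,
\begin{equation}\label{admissible}
\beta|a|^2-\beta\inv|b|^2+\alpha|b-ra|^2\leq C\alpha|a-rb|^2.
\end{equation}

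\begin{lemma}\label{scalars}
Every $r\in(0,1)$ is $(1,C)$-admissible for all $C\geq1$. For every $r\in(0,1/2)$, there is $C_r$ such that $r$ is $(2,C)$-admissible for all $C\geq C_r$. One may take $C_{1/3}=26$.
\end{lemma}

\begin{proof}
For $\beta=C=1$ and $\alpha=(1-r^2)\inv$, the two sides of (\ref{admissible}) are equal. This gives the first statement.

For $\beta=2$ and $r<1/2$, choose $\alpha>0$ so small that $\eta=\frac12-2r^2-\alpha(1-r^2)^2>0$, and set $\theta=2r-\alpha r(1-r^2)$. With $h=a-rb$, the left hand side of (\ref{admissible}) equals
$$
(2+\alpha r^2)|h|^2+2\theta\,{\rm Re}(h\bar b)-\eta|b|^2\leq\big(2+\alpha r^2+\theta^2/\eta\big)|h|^2.
$$
For $r=1/3$ and $\alpha=1/4$, we have $\eta=13/162$ and $\theta=16/27$. The last coefficient is then $\frac{73}{36}+\frac{512}{117}<\frac{26}4$.
\end{proof}

Now fix $C\geq1$ and an infinite cardinal $\kappa$. A {\em system} is a pair $(X,\Gamma)$, where $X\neq\{0\}$ is a $C$-tight space of density character at most $\kappa$ and $\Gamma$ is a group of cardinality at most $\kappa$ acting on $X$ by linear isometries, not necessarily faithfully. A system $(X',\Gamma')$ is an {\em extension} of $(X,\Gamma)$ if $\Gamma\leq\Gamma'$, the space $X$ is isometrically a subspace of $X'$, and there are a decomposition $X'=X\oplus Z$ and a form $E$ on $Z$ with the following properties.
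\begin{itemize}
\item[(i)] For every $q\in\ku E_C(X)$, the orthogonal sum $q\oplus E$ belongs to $\ku E_C(X')$.
\item[(ii)] The group $\Gamma$ preserves $X$ and $Z$. It acts on $X$ as before, and on the Hilbert space $(Z,E)$ as the sum of $\kappa$ copies of its left regular representation.
\end{itemize}

\begin{prop}\label{step}
Let $(X,\Gamma)$ be a system and let $D$ be a dense subset of the unit sphere of $X$ with $|D|\leq\kappa$. Suppose that a $(\beta,C)$-centre $(x^*,c_x)$ is given at each $x\in D$, and let $R$ be a non-empty countable set of $(\beta,C)$-admissible numbers.

Then there is an extension $(X',\Gamma')$, with projection $P\colon X'\to X$ along $Z$, that has the following property. For all $x,y\in D$ and $r\in R$, there are distinct $s_1,s_2,\ldots\in\Gamma'$ such that
$$
s_nz\longrightarrow r\,x^*(Pz)\,y\quad\text{weakly, for all }z\in X'.
$$
\end{prop}

\begin{proof}
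Take a set $S$ of cardinality $\kappa$ and label each $s\in S$ by a triple $(x_s,y_s,r_s)\in D\times D\times R$, using every triple infinitely often. Let $\alpha_s$ witness the admissibility of $r_s$. We let $\Gamma'$ be the free product of $\Gamma$ and the free group on $S$.

The Bass--Serre tree of $\Gamma'$ \cite{serre} has vertex set $\Gamma'/\Gamma$ and, for each $(g,s)\in\Gamma'\times S$, one edge joining $g\Gamma$ to $gs\Gamma$. The group $\Gamma'$ acts freely on the edges. The neighbours of the root $o=\Gamma$ are the pairwise distinct vertices $\gamma s^{\pm1}\Gamma$, for $\gamma\in\Gamma$ and $s\in S$. Let $V=\bigoplus_vX_v$ be the algebraic representation of $\Gamma'$ induced from $X$. Thus $X_o=X$ and $gX_v=X_{gv}$, and we norm each $X_v$ so that the maps $g\colon X_v\to X_{gv}$ are isometries.

If the edge $(g,s)$ joins $u=g\Gamma$ to $v=gs\Gamma$, we mark the unit vectors
$$
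x_{uv}=gy_s\in X_u\qquad\text{and}\qquad x_{vu}=gsx_s\in X_v.
$$
Transporting the given centres at $y_s$ and $x_s$ by $g$ and $gs$ respectively, we obtain centres $(x^*_{uv},c_{uv})$ and $(x^*_{vu},c_{vu})$ at these vectors. Also put $r_{uv}=r_{vu}=r_s$ and $\alpha_{uv}=\alpha_{vu}=\alpha_s$. All these data are $\Gamma'$-equivariant.

For any adjacent vertices $u$ and $v$, let $V_{uv}$ be the sum of those $X_w$ for which $w$ is closer to $v$ than to $u$. We define linear maps $P_u\colon V\to X_u$ by requiring that $P_u$ be the identity on $X_u$ and that
\begin{equation}\label{projections}
P_uz=r_{uv}\,x^*_{vu}(P_vz)\,x_{uv}\qquad\text{for }z\in V_{uv}.
\end{equation}
This determines $P_u$ on $X_w$ by induction on the distance from $u$ to $w$, and $gP_u=P_{gu}g$ for all $g\in\Gamma'$. Now set $a_{uv}=x^*_{uv}\circ P_u$ and
$$
E_{uv}(z)=c_{uv}(P_uz)+\alpha_{uv}\big|a_{uv}(z)-r_{uv}a_{vu}(z)\big|^2.
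$$
By (\ref{projections}), the non-negative hermitian form $E_{uv}$ vanishes on $V_{uv}$. Its value is therefore unchanged when a vector of $V_{uv}$ is added to the argument. Finally, for a vertex $v$ and $q\in\ku E_C(X_v)$, put
$$
Q_{v,q}(z)=q(P_vz)+\sum_{u\neq v}E_{u\hat u}(z),
$$
where $\hat u$ denotes the neighbour of $u$ closest to $v$. The sum is finite, since $z\in V_{u\hat u}$ unless $u$ lies on a geodesic from $v$ to the support of $z$.

Each $Q_{v,q}$ is positive definite. Indeed, given $z\neq0$, let $u$ be a vertex of its support farthest from $v$ and let $z_u$ be the component of $z$ in $X_u$. If $u=v$, then $Q_{v,q}(z)=q(z)>0$. Otherwise $z-z_u\in V_{u\hat u}$, and so, by (\ref{centre}),
$$
E_{u\hat u}(z)=E_{u\hat u}(z_u)=c_{u\hat u}(z_u)+\alpha_{u\hat u}(1-r_{u\hat u}^2)^2\,|x^*_{u\hat u}(z_u)|^2>0.
$$

We claim that
\begin{equation}\label{comparison}
Q_{v,q}\leq C\,Q_{v',q'}
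\end{equation}
for all vertices $v,v'$ and all $q\in\ku E_C(X_v)$ and $q'\in\ku E_C(X_{v'})$. To see this, fix $z\in V$ and let $v=v_0,\ldots,v_n=v'$ be the geodesic from $v$ to $v'$. A vertex off this geodesic contributes the same non-negative term to $Q_{v,q}(z)$ and to $Q_{v',q'}(z)$, so we need only compare the remaining terms. Write
$$
z_i=P_{v_i}z,\qquad a_i=a_{v_{i-1}v_i}(z),\qquad b_i=a_{v_iv_{i-1}}(z),
$$
and let $r_i,\alpha_i$ be the constants of the edge between $v_{i-1}$ and $v_i$. By the first inequality in (\ref{centre}),
$$
q(z_0)+\sum_{i=1}^nE_{v_iv_{i-1}}(z)\leq\sum_{i=0}^n\norm{z_i}^2+\sum_{i=1}^n\Big(\alpha_i|b_i-r_ia_i|^2-\beta\inv|b_i|^2\Big).
$$
By the second inequality in (\ref{centre}),
$$
Cq'(z_n)+C\sum_{i=1}^nE_{v_{i-1}v_i}(z)\geq\sum_{i=0}^n\norm{z_i}^2+\sum_{i=1}^n\Big(C\alpha_i|a_i-r_ib_i|^2-\beta|a_i|^2\Big).
$$
Applying (\ref{admissible}) to each edge now gives (\ref{comparison}).

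It follows that the $Q_{v,q}$ all define equivalent euclidean norms on $V$. Let $X'$ be the completion, which has density character at most $\kappa$. As $\Gamma'$ permutes the forms $Q_{v,q}$, it acts on $X'$ by bounded operators. By Theorem \ref{completion}, we can give $X'$ a $\Gamma'$-invariant $C$-tight norm $\norm\cdot'$ for which every $Q_{v,q}$ belongs to $\ku E_C(X')$.

Let us check that $(X',\Gamma')$ is an extension of $(X,\Gamma)$. From now on, $\hat u$ is taken with respect to the root $o$. The form $E=\sum_{u\neq o}E_{u\hat u}$ vanishes on $X$, so $Q_{o,q}$ restricts to $q$ there. Hence $q(z)\leq(\norm z')^2\leq Cq(z)$ for all $z\in X$ and $q\in\ku E_C(X)$. Since $X$ is $C$-tight, this forces $\norm z'=\norm z$. As $q\circ P_o\leq Q_{o,q}$, the map $P_o$ extends to a bounded projection $P$ of $X'$ onto $X$, which commutes with $\Gamma$. With $Z=\ker P$, we have $Q_{o,q}=q\oplus E|_Z$, and this proves (i).

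For each neighbour $u$ of $o$, let $Z_u$ be the closure of $({\rm Id}-P)V_{ou}$. These are non-zero subspaces whose span is dense in $Z$. A summand $E_{w\hat w}$ of $E$ vanishes on $X+V_{ou}$ unless $w$ is closer to $u$ than to $o$, so the $Z_u$ are pairwise orthogonal with respect to $E$. Moreover, $\Gamma$ preserves $E$ and $\gamma Z_u=Z_{\gamma u}$ for $\gamma\in\Gamma$. Since $\Gamma$ permutes the neighbours of $o$ freely and with $\kappa$ orbits, (ii) follows.

Finally, let $s_1,s_2,\ldots\in S$ be distinct letters labelled $(x,y,r)$ and put $u_n=s_n\inv\Gamma$. The edge $(s_n\inv,s_n)$ joins $u_n$ to $o$, and its marked vectors are $x_{u_no}=s_n\inv y$ and $x_{ou_n}=x$. A given $z\in V$ belongs to $V_{u_no}$ for all large $n$, and then (\ref{projections}) gives
$$
Ps_nz=s_nP_{u_n}z=r\,x^*(Pz)\,y.
$$
For these $n$, we also have $s_nz\in V_{o,\,s_n\Gamma}$, whence $s_nz-r\,x^*(Pz)\,y\in Z_{s_n\Gamma}$. These differences form a bounded orthogonal sequence and so tend weakly to $0$. As the $s_n$ are isometries, the convergence extends from $V$ to all of $X'$.
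\end{proof}


\section{Weak transitivity and maximal bounded groups}\label{maximal}
Proposition \ref{step} deals with the vectors of $X$, but creates new vectors in doing so. However, the new space is tight with the same constant, and so we may iterate.

\begin{thm}\label{iteration}
Let $0<r<1/2$ and $C\geq C_r$. Then every system $(X,\Gamma)$ has an extension $(Y,\Lambda)$ such that $\Lambda$ acts weakly $r$-transitively on $Y$.
\end{thm}

\begin{proof}
Put $(X_0,\Gamma_0)=(X,\Gamma)$. Given $(X_n,\Gamma_n)$, choose a dense subset $D_n$ of the unit sphere of $X_n$ with $|D_n|\leq\kappa$. By Lemmas \ref{centres} and \ref{scalars}, Proposition \ref{step} applies with $\beta=2$ and $R=\{r\}$. Let $(X_{n+1},\Gamma_{n+1})$ be the resulting extension, with decomposition $X_{n+1}=X_n\oplus Z_{n+1}$ and form $E_{n+1}$. The group $\Lambda=\bigcup_n\Gamma_n$ acts by isometries on the completion $Y$ of $\bigcup_nX_n$.

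For $q\in\ku E_C(X_n)$, the form $q\oplus E_{n+1}\oplus E_{n+2}\oplus\cdots$ extends by continuity to an element of $\ku E_C(Y)$. Hence the two continuous functions
$$
z\mapsto\max_{q\in\ku E_C(Y)}q(z)\qquad\text{and}\qquad z\mapsto\min_{q\in\ku E_C(Y)}Cq(z)
$$
agree with $\norm z^2$ on each $X_n$, and so $Y$ is $C$-tight. Also, $Y=X\oplus Z$, where $Z$ is the hilbertian sum of the spaces $(Z_n,E_n)$. The regular representation of $\Gamma_n$ restricts on $\Gamma$ to a sum of at most $\kappa$ copies of the regular representation of $\Gamma$. Thus $(Y,\Lambda)$ is an extension of $(X,\Gamma)$.

Let $x,y\in Y$ be unit vectors and let $\delta>0$. For some $n$, there are $x',y'\in D_n$ with $\norm{x-x'}<\delta$ and $\norm{y-y'}<\delta$. Choose $s_k\in\Lambda$ so that $s_kx'\to ry'$ weakly. As $Y$ is reflexive, the sequence $(s_kx)$ has a weak cluster point, and this lies within $2\delta$ of $ry$. Since $\delta$ was arbitrary, $ry$ belongs to the weak closure of $\Lambda x$.
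\end{proof}

The next lemma is a quantitative version of the familiar fact that convex transitive norms are maximal (see \cite[Section 1.3]{survey}).

\begin{lemma}\label{zorn}
Let $G$ be a weakly $r$-transitive group of isometries of $Y$. Then every $G$-invariant equivalent norm $N$ satisfies $rN(y)\leq N(x)$ for all unit vectors $x,y\in Y$. Moreover, $G$ is contained in a maximal bounded group $M$, and any such $M$ is irreducible with $\norm M\leq1/r$.
\end{lemma}

\begin{proof}
The first statement holds because $N$ is weakly lower semicontinuous and constant on $Gx$. Now let $M$ be any bounded group containing $G$ and let $N$ be an $M$-invariant equivalent norm. For $g\in M$ and a unit vector $x$, put $y=gx/\norm{gx}$. Then
$$
N(x)=N(gx)=\norm{gx}\,N(y)\geq r\norm{gx}\,N(x),
$$
so $\norm M\leq1/r$. The union of a chain of bounded groups containing $G$ is therefore bounded, and Zorn's lemma applies. Lastly, closed subspaces are weakly closed, so $G$ has no non-trivial closed invariant subspace.
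\end{proof}

We can now prove the general form of Theorem \ref{reps intro}, which is the case $\kappa=\aleph_0$ and $r=1/3$ below.

\begin{thm}\label{reps}
Let $\pi$ be a bounded representation of a group $\Gamma$ on a Hilbert space $\ku H\neq\{0\}$, and let $\kappa$ be an infinite cardinal with $|\Gamma|\leq\kappa$ and $\dim\ku H\leq\kappa$. Let $\sigma$ be the sum of $\kappa$ copies of the left regular representation of $\Gamma$. Then, for every $0<r<1/2$, the image of $\pi\oplus\sigma$ is contained in an irreducible maximal bounded group $M$ with
$$
\norm M\leq r\inv\max\big(\norm\pi,\sqrt{C_r}\,\big).
$$
\end{thm}

\begin{proof}
Put $C=\max(\norm\pi^2,C_r)$. By Corollary \ref{invariant tight}, there is a $\Gamma$-invariant $C$-tight renorming $X$ of $\ku H$ such that the square $q$ of the original norm belongs to $\ku E_C(X)$. Let $(Y,\Lambda)$ be the extension of $(X,\Gamma)$ given by Theorem \ref{iteration}. On the Hilbert space $(Y,q\oplus E)$, the group $\Gamma$ acts as $\pi\oplus\sigma$. By Lemma \ref{zorn}, the image of $\Lambda$ lies in an irreducible maximal bounded group $M$ whose bound in the norm of $Y$ is at most $1/r$. As $q\oplus E\in\ku E_C(Y)$, its bound in the euclidean norm is at most $\sqrt C/r$.
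\end{proof}


\section{Subspaces of hilbertian spaces with maximal norms}\label{subspaces}
Following \cite{BCL}, we say that $X$ is {\em $2$-uniformly convex and $2$-uniformly smooth} if there is $K\geq1$ such that, for all $x,y\in X$,
\begin{equation}\label{power type}
\norm x^2+K\inv\norm y^2\leq\tfrac12\big(\norm{x+y}^2+\norm{x-y}^2\big)\leq\norm x^2+K\norm y^2.
\end{equation}
The first part of the next lemma is essentially \cite[Remark 3.3]{CC}.

\begin{lemma}\label{which tight}
A hilbertian space $X$ is tight if and only if it satisfies (\ref{power type}) for some $K$. Moreover, every hilbertian space has tight renormings at Banach--Mazur distance arbitrarily close to $1$ from it.
\end{lemma}

\begin{proof}
Suppose that $X$ is $C$-tight, and choose $p,q\in\ku E_C(X)$ with $p(x)=\norm x^2=Cq(x)$. The parallelogram law for $p$ and $Cq$ gives (\ref{power type}) with $K=C$.

For the remaining statements, fix $q_0\in\ku E_{C_0}(X)$ for some $C_0$. Let $x$ be a unit vector with norming functional $x^*$, and write $z=tx+w$ with $t=x^*(z)$. Note that $\norm{x+\lambda w}\geq1$ for all scalars $\lambda$.

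Assume (\ref{power type}). Its second inequality for the pair $(x,w)$ and its first inequality for the pair $(x+w/2,w/2)$ yield
$$
1+(2K)\inv\norm w^2\leq\norm{x+w}^2\leq1+2K\norm w^2.
$$
By homogeneity, $c(z)=q_0(w)/(2K)$ defines a $(1,C)$-centre at $x$, where $C=4K^2C_0$. The forms $|x^*|^2+c$ and $C\inv|x^*|^2+c$ then show that $X$ is $C$-tight.

Now let $X$ be any hilbertian space, let $0<\eps<1$ and put $C=2+4C_0(1+\eps\inv)$. Define
$$
p(z)=(1-\eps)|t|^2+\eps q_0(z),\qquad Cq(z)=(1+\eps)|t|^2+(1+\eps\inv)C_0\,q_0(w).
$$
Using $\norm z\leq|t|+\norm w$ and $\norm w\leq2\norm z$, we see that $p,q\in\ku E_C(X)$. The $C$-tight norm $N$ given by Theorem \ref{completion} for $\ku Q=\ku E_C(X)$ does not depend on $x$ and satisfies $p\leq N^2\leq Cq$. Hence $1-\eps\leq N(x)^2\leq1+\eps$ for every unit vector $x$.
\end{proof}

To keep control of a given subspace, we first glue its unit vectors with coefficients tending to $1$. This squares the constant $C$, but needs to be done only once.

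\begin{thm}\label{embedding}
Let $X\neq\{0\}$ be a tight space of density character at most $\kappa$, where $\kappa$ is infinite. Then there is a hilbertian space $Y$ of density character $\kappa$, with a maximal norm, that contains $X$ isometrically as a $1$-complemented subspace. Moreover, the unit sphere of $X$ lies in the closure of a single orbit of the isometry group of $Y$, and this group contains a subgroup that is weakly $\frac13$-transitive for some equivalent norm.
\end{thm}

\begin{proof}
Suppose that $X$ is $C_0$-tight and put $C=\max(C_0^2,26)$. Then $X$ is $C$-tight and, by Lemma \ref{centres}, it has a $(1,C)$-centre at every unit vector. Choose a dense subset $D$ of its unit sphere with $|D|\leq\kappa$. By Lemma \ref{scalars}, we may apply Proposition \ref{step} to $X$ and the trivial group, with $\beta=1$ and $R=\{1-1/k\;:\;k\geq2\}$. This gives an extension $(X_1,\Gamma_1)$. By Theorem \ref{iteration}, the latter has an extension $(Y,\Lambda)$ with $\Lambda$ weakly $\frac13$-transitive. Write $Y=X_1\oplus Z$, and let $P\colon Y\to X$ be the composition of the projections $Y\to X_1\to X$.

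By Lemma \ref{zorn}, the image of $\Lambda$ is contained in a maximal bounded group $M$. By Corollary \ref{invariant tight}, $M$ preserves a tight norm $N$ on $Y$. This norm is maximal, and it is uniformly convex by Lemma \ref{which tight}.

Let $x,y\in D$ and $r\in R$, and take $s_n\in\Gamma_1$ as in Proposition \ref{step}. The $s_n$ are distinct and $\Gamma_1$ acts on $Z$ as a multiple of its regular representation, so $s_nz\to0$ weakly for $z\in Z$. Consequently,
\begin{equation}\label{rank one}
s_nz\longrightarrow r\,x^*(Pz)\,y\quad\text{weakly, for all }z\in Y.
\end{equation}
As $N$ is invariant and weakly lower semicontinuous, letting $r\to1$ gives
$$
|x^*(Pz)|\,N(y)\leq N(z).
$$
Taking $z=x$, we see that $N$ is constant on $D$. After rescaling, $N$ thus extends the norm of $X$. Taking the supremum over $x\in D$ then gives $N(Pz)\leq N(z)$, so $X$ is $1$-complemented in $(Y,N)$.

Finally, (\ref{rank one}) shows that $y$ belongs to the weak closure of $Mx$. Since $N(y)=N(x)$ and $N$ is uniformly convex, $y$ belongs to the norm closure of $Mx$. This closure therefore contains $D$, and hence the whole unit sphere of $X$.
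\end{proof}

\begin{proof}[Proof of Theorem \ref{embedding intro}]
Existence, in both the almost isometric and the isometric case, follows from Lemma \ref{which tight} and Theorem \ref{embedding}. Conversely, suppose that $X$ is a subspace of a hilbertian space $Y$ and that its unit sphere lies in the closure of one orbit of the isometry group of $Y$. By Corollary \ref{invariant tight}, that group preserves a tight norm, which must be constant on the unit sphere of $X$. So $X$ satisfies (\ref{power type}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\kappa=\dim\ku H$. For each $n$, apply Theorem \ref{embedding} to a tight space within Banach--Mazur distance $2$ of $\ell_1^n$. The resulting space is isomorphic to $\ku H$, so we obtain an equivalent maximal norm $N_n$ on $\ku H$. As $\ell_1^n$ is at distance $\sqrt n$ from $\ell_2^n$, the norm $N_n$ is at distance at least $\sqrt n/2$ from the euclidean norm.

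Let $M_n$ be the isometry group of $N_n$. If $M_n$ were unitarisable, then by maximality it would be the full isometry group of a euclidean norm, and $N_n$ would be a multiple of that norm. So $M_n$ is not unitarisable for $n>4$. Now let $\delta_n$ be the supremum of the Banach--Mazur distances from $\ku H$ to its $M_n$-invariant renormings. This number depends only on the conjugacy class of $M_n$. It is finite by the first statement of Lemma \ref{zorn}, and $\delta_n\geq\sqrt n/2$. Hence the $M_n$ fall into infinitely many conjugacy classes.
\end{proof}

Theorem \ref{embedding intro} shows that the isometry group of a hilbertian space can move any unit vector of a non-euclidean subspace arbitrarily close to any other. Our method does not achieve this on the whole space. To do so, one would need $(1,C)$-centres at every stage of the iteration, whereas Lemma \ref{centres} provides only $(2,C)$-centres and $(1,C^2)$-centres. Nor do we know whether the summand $\sigma$ can be omitted from Theorem \ref{reps}. The following known questions (see \cite{FR, survey}) thus remain.

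\begin{prob}
Is every equivalent almost transitive norm on a Hilbert space euclidean? Does every bounded subgroup of $\GL(\ku H)$ lie in a maximal bounded subgroup of $\GL(\ku H)$ itself?
\end{prob}


\end{document}
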